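\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Ezero}{\mathbb{E}_0}
\newcommand{\Eone}{\mathbb{E}_1}
\newcommand{\Einf}{\mathbb{E}_\infty}
\newcommand{\Etree}{\mathbb{E}_{\mathrm{T}}}
\newcommand{\leB}{\le_B}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\res}{\upharpoonright}
\newcommand{\Sig}{\mathbf{\Sigma}^1_2}

\newtheorem{introtheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}

\title[Countable Borel equivalence relations have no intermediate nodes]
{There are no intermediate nodes among the countable Borel equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the only countable Borel equivalence relations comparable with all
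others under Borel reducibility are the hyperfinite and the universal ones. In
fact, if $E$ is of neither kind, then every analytic quasi-order embeds into the
countable Borel equivalence relations incomparable with $E$. Consequently, the
classical dichotomies are the only ones splitting the countable Borel equivalence
relations into a lower cone and an upper cone. We also prove that Borel
reducibility of treeable countable Borel equivalence relations is a universal
$\Sig$ quasi-order.
\end{abstract}

\maketitle

\section*{Introduction}

Given equivalence relations $E$ and $F$ on standard Borel spaces, we write
$E \leB F$ if there is a \emph{Borel reduction} of $E$ to $F$, that is, a Borel
map under which two points are $E$-related exactly when their images are
$F$-related. An equivalence relation is \emph{countable} if its classes are
countable. A countable Borel equivalence relation is \emph{smooth} if it is Borel
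reducible to equality on $2^\N$, \emph{hyperfinite} if it is an increasing union
of Borel equivalence relations with finite classes, \emph{treeable} if it is
generated by an acyclic Borel graph, and \emph{universal} if every countable
Borel equivalence relation is Borel reducible to it.

The bottom of the reducibility order is a chain. By the dichotomy theorems of
Silver \cite{Silver} and Harrington--Kechris--Louveau \cite{HKL}, it consists of
equality on the sets $1, 2, \ldots, \N, 2^\N$, followed by the relation $\Ezero$
of eventual agreement on $2^\N$. Each member of this chain is a \emph{node}: it
is comparable with everything. Kechris--Louveau \cite[Theorem 2]{KL} showed that
the class of all Borel equivalence relations has no other nodes.
Clemens--Lecomte--Miller \cite{CLM} went further, showing that the relations
incomparable with any given $E \not\leB \Ezero$ have cofinal essential
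complexity, and thereby excluded a much broader class of dichotomy theorems.

Both proofs play the relation $\Eone$ of eventual agreement on $(2^\N)^\N$
against Polish group actions. They say nothing about the order on the countable
Borel equivalence relations, as $\Eone$ is itself incomparable with every
non-hyperfinite one. That order has an additional node at the top, and much is
known about what lies in between (see \cite{KechrisCBER}). Adams--Kechris
\cite{AK} embedded the inclusion order on Borel sets into it, Hjorth
\cite{Hjorth} found continuum many incomparable treeable relations, and
Conley--Miller \cite{CM} obtained anti-basis theorems for measure reducibility.
These results rest on ergodic theory. They therefore do not exclude a node which
is hyperfinite modulo every measure, or one to which every countable Borel
equivalence relation is reducible modulo every measure. As far as we know, the
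existence of further nodes has remained open. Here we show that there are none.

We say that a quasi-order $\preceq$ on a Polish space \emph{embeds} into a class
of countable Borel equivalence relations if there is a Borel family $(R_x)$ of
members of the class (in the sense of \S\ref{preliminaries}) such that
$x \preceq y \iff R_x \leB R_y$.

\begin{introtheorem} \label{intro:nodes}
Suppose that $E$ is a countable Borel equivalence relation. Then exactly one of
the following holds:
\begin{enumerate}
\item The relation $E$ is hyperfinite or universal.
\item Every analytic quasi-order embeds into the class of countable Borel
equivalence relations incomparable with $E$.
\end{enumerate}
\end{introtheorem}

This determines the dichotomy theorems of the classical form that hold for
countable relations.

\begin{introtheorem} \label{intro:dichotomy}
Suppose that $F$ and $F'$ are countable Borel equivalence relations, and that
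every countable Borel equivalence relation $E$ satisfies exactly one of
$E \leB F$ and $F' \leB E$. Then $F$ is smooth and $F'$ is hyperfinite.
\end{introtheorem}

We also find the exact complexity of the order. Adams--Kechris \cite{AK} proved
that it is $\Sig$-complete as a set of pairs, and Gao \cite{Gao} proved that
every analytic equivalence relation is Borel reducible to Borel bi-reducibility.

\begin{introtheorem} \label{intro:universal}
Every $\Sig$ quasi-order embeds into the class of treeable countable Borel
equivalence relations.
\end{introtheorem}

The proofs use a family of treeable relations $G_\lambda$, induced by
non-singular Bernoulli actions of the kind studied by Vaes--Wahl \cite{VW}. Two
features of this family allow us to pass from almost-everywhere statements to
Borel ones. The relation $G_\lambda$ is hyperfinite on every null Borel set,
which handles relations near the bottom of the order. And a single point of a
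copy of $G_\lambda$, inside any countable Borel equivalence relation, determines
$\lambda$ up to countably many possibilities. Together with a theorem of Marks
\cite{Marks} and a diagonal argument, this handles relations near the top.

Several of our tools are adapted from elsewhere. Proposition
\ref{entropy:main} is a weighted form of the edge-vertex entropy inequality for
factors of independent processes (see \cite{BS, CHV}). Proposition
\ref{null:trees} is close to the work of Naryshkin--Vaccaro \cite{NV} on
amenability of treeings. Proposition \ref{cores:main} is a pointwise relative of
the separability arguments of \cite{Hjorth, CM}. The use of Borel uniformization
to code $\Sig$ statements comes from \cite{AK}, and the proof of Proposition
\ref{switches:diagonal} follows the pattern of universality proofs in
computability theory (see \cite{BernardiSorbi}).

In \S\ref{preliminaries}, we collect the known results that we use. In
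\S\ref{entropy}, we define the actions and show that their small sets are sparse.
In \S\ref{null}, we define $G_\lambda$ and determine its hyperfinite invariant
pieces. In \S\ref{cores}, we recover $\lambda$ from a point of a copy of
$G_\lambda$. In \S\ref{switches}, we build families of relations whose strength
is controlled by the well-foundedness of a tree. And in \S\ref{results}, we prove
the three theorems.

\section{Preliminaries} \label{preliminaries}

We use the basic facts on category, measure, and uniformization in
\cite{Kechris} without further citation. In particular, the Lusin--Novikov
theorem ensures that if $\phi$ is a Borel reduction of $E$ to $F$, both countable
and Borel, then the $F$-saturation $A$ of the image of $\phi$ is Borel and
$F \res A \leB E$.

A \emph{Borel family} $(F_w)_{w \in W}$ is given by a countable Borel equivalence
relation $F$ and an $F$-invariant Borel map into a standard Borel space $W$,
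with $F_w$ denoting the restriction of $F$ to the (possibly empty) fiber over
$w$. We call $F$ the \emph{sum} of the family, and write
$F = \bigoplus_{w \in W} F_w$.

\begin{theorem}[Feldman--Moore] \label{pre:FM}
Every countable Borel equivalence relation is induced by a continuous action of a
countable group, for a suitable zero-dimensional Polish topology generating the
given Borel sets.
\end{theorem}

\begin{proof}
Combine \cite[Theorem 1]{FM} with \cite[\S13]{Kechris}.
\end{proof}

\begin{proposition} \label{pre:extension}
Suppose that $Y$ is a Polish space and $R \subseteq Y \times [1,2]$ is an
analytic set whose vertical sections have at most one point. Then $R$ is
contained in the graph of a Borel function.
\end{proposition}

\begin{proof}
Apply the first reflection theorem \cite[Theorem 35.10]{Kechris}.
\end{proof}

\begin{proposition}[Kechris--Solecki--Todorcevic] \label{pre:KST}
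Every Borel graph of bounded degree has a Borel coloring with finitely many
colors and a Borel maximal independent set.
\end{proposition}

\begin{proof}
See \cite[\S4]{KST}.
\end{proof}

\begin{theorem}[Dougherty--Jackson--Kechris] \label{pre:DJK}
A countable Borel equivalence relation is hyperfinite if and only if it is an
increasing union of smooth Borel equivalence relations, if and only if it is
Borel reducible to $\Ezero$. There is a universal countable Borel equivalence
relation $\Einf$.
\end{theorem}

\begin{proof}
See \cite{DJK}.
\end{proof}

\begin{theorem}[Jackson--Kechris--Louveau] \label{pre:JKL}
Among countable Borel equivalence relations, treeability is closed downward under
$\leB$, and there is a treeable relation $\Etree$ to which every treeable
relation is Borel reducible.
\end{theorem}

\begin{proof}
See \cite[\S3]{JKL}.
\end{proof}

\begin{theorem}[Adams--Spatzier] \label{pre:AS}
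There are a countable Borel equivalence relation $N$ and a Borel probability
measure $m$ such that $N$ is not treeable on any $m$-conull invariant Borel set.
\end{theorem}

\begin{proof}
By \cite{AS}, any free ergodic probability-measure-preserving action of an
infinite countable group with property (T) yields an example.
\end{proof}

\begin{theorem}[Marks] \label{pre:Marks}
Suppose that $(F_w)_{w \in W}$ is a Borel family and
$\Etree \leB \bigoplus_{w \in W} F_w$. Then $\Etree \leB F_w$ for some $w \in W$.
\end{theorem}

\begin{proof}
It is shown in \cite{Marks} that every $\Etree$-invariant Borel map into $2^\N$
has a fiber on which $\Etree$ remains universal among treeable countable Borel
equivalence relations. Apply this to the composition of the reduction with the
map into $W$.
\end{proof}

\begin{proposition} \label{pre:complexity}
Suppose that $(F_v)_{v \in V}$ and $(F'_w)_{w \in W}$ are Borel families. Then
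$\{(v,w) \mid F_v \leB F'_w\}$ is $\Sig$.
\end{proposition}

\begin{proof}
The codes for Borel functions form a co-analytic set, on which the property of
coding a reduction of $F_v$ to $F'_w$ is co-analytic. See \cite{AK}.
\end{proof}

\begin{theorem}[Kond\^o] \label{pre:Kondo}
Every $\Sig$ subset of a product of two Polish spaces has a $\Sig$
uniformization.
\end{theorem}

\begin{proof}
See \cite[\S38]{Kechris}.
\end{proof}

A \emph{hierarchy} along a tree $T \subseteq \N^{<\N}$ over $b \in 2^\N$ is a
sequence $H = (H_t)_{t \in \N^{<\N}}$ of reals such that $H_t = 0$ for
$t \notin T$, and $H_t$ is the Turing jump of the join of $b$ and
$(H_{t \smallfrown n})_{n \in \N}$ for $t \in T$. This is a Borel condition on
$(T,b,H)$. If $T$ is well-founded, then there is a unique hierarchy along $T$
over $b$, which is therefore a Borel function of $b$.

\begin{proposition} \label{pre:hierarchy}
Suppose that $H$ is a hierarchy along $T$ over $b$, and $H$ is $\Delta^1_1(b)$.
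Then $T$ is well-founded.
\end{proposition}

\begin{proof}
If $t_0, t_1, \ldots$ are the nodes of a branch through $T$, then $H_{t_n}$
computes $b$ and the jump of $H_{t_{n+1}}$. By \cite{EP}, if $\alpha <
\omega_1^b$ is a limit and a real computes $b^{(\beta)}$ for all $\beta <
\alpha$, then its double jump computes $b^{(\alpha)}$. By induction, every
$H_{t_n}$ computes $b^{(\alpha)}$ for all $\alpha < \omega_1^b$. So $H$ computes
every $\Delta^1_1(b)$ real, including its own jump, which is impossible.
\end{proof}

We will combine this with the fact that for every Borel function $f$ on $2^\N$
there exists $b$ for which $f(b)$ is $\Delta^1_1(b)$. Indeed, any $b$ such that
the graph of $f$ is $\Delta^1_1(b)$ will do.

\begin{proposition} \label{pre:cover}
Suppose that $(\mu_w)_{w \in W}$ is a Borel assignment of probability measures on
a Cantor space $X$, $B \subseteq W \times X$ is a Borel set with
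$\mu_w(B_w) = 0$ for all $w$, and $(\eta_n)_{n \in \N}$ is a sequence of positive
reals. Then there are clopen sets $C_n(w)$, depending on $w$ in a Borel fashion,
such that $\mu_w(C_n(w)) \le \eta_n$ and $B_w \subseteq \bigcup_n C_n(w)$.
\end{proposition}

\begin{proof}
Consider the Borel sets $A \subseteq W \times X$ such that, for all $\eta > 0$,
one can choose clopen sets $I_j(w)$ in a Borel fashion whose union contains $A_w$
and has measure at most $\mu_w(A_w) + \eta$. They include the algebra generated
by products of Borel sets with clopen sets, and form a monotone class. So we can
cover $B_w$ by pairwise disjoint clopen sets $I_j(w)$ of total measure at most
$\eta_0$. Set $j_0 = 0$, let $j_{n+1} > j_n$ be least with
$\sum_{j \ge j_{n+1}} \mu_w(I_j(w)) \le \eta_{n+1}$, and set
$C_n(w) = \bigcup_{j_n \le j < j_{n+1}} I_j(w)$.
\end{proof}

\section{Entropy} \label{entropy}

Set $d = 10^4$ and $\delta = e^{-240}$. Let $\Gamma$ be the free product of $d$
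groups of order two, and let $S$ be its standard generating set. The Cayley graph
of $\Gamma$, with edges $\{\gamma, \gamma s\}$, is a $d$-regular tree. Let $X$ be
the compact space of orientations of this tree, on which $\Gamma$ acts by left
translation. For $s \in S$, set $e_s = \{1, s\}$, and let $\sigma_s(x)$ be $1$ or
$-1$ according to whether or not $x$ directs $e_s$ away from the identity.

For $\lambda \in [1,2]$, let $\mu_\lambda$ be the measure under which each edge
is independently directed away from the identity with probability
$\lambda/(1+\lambda)$. Translation by $s$ reverses $e_s$, and carries the
direction away from the identity on any other edge $e$ to the direction away from
the identity on $se$. Hence
\begin{equation} \label{eq:RN}
\mu_\lambda(sA) = \int_A \lambda^{-\sigma_s} \, d\mu_\lambda
\end{equation}
for all Borel sets $A \subseteq X$. Each non-identity element of $\Gamma$ moves
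infinitely many edges, and therefore fixes only a null set.

For a bounded Borel function $h \colon X \to [0,\infty)$, set
$\|h\| = \int h \, d\mu_\lambda$ and
\[
\Ent(h) = \int h \log h \, d\mu_\lambda - \|h\| \log \|h\|, \qquad
h^s(x) = \lambda^{-\sigma_s(x)} h(sx).
\]
Then $h^s \mu_\lambda$ is the image of $h \mu_\lambda$ under $s$, so the measure
$(h \wedge h^s) \mu_\lambda$ is $s$-invariant, where $\wedge$ denotes pointwise
minimum.

\begin{proposition} \label{entropy:main}
Suppose that $\lambda \in [1,2]$ and $h \colon X \to [0,\infty)$ is bounded and
Borel. Then $\sum_{s \in S} \Ent(h \wedge h^s) \le 2\,\Ent(h) + 3d\|h\|$.
\end{proposition}

\begin{proof}
Both sides are continuous under bounded almost everywhere convergence, so we need
only consider functions depending on finitely many edges. Order the edges at
random, using independent uniformly distributed labels. Given such a function $g$
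and an edge $e$, let $g_{<e}$ and $g_{\le e}$ be the conditional expectations of
$g$ given the directions of the edges before $e$, and of those up to and
including $e$. Let $I_e(g)$ be the average, over the order, of
\[
\int g_{\le e} \log(g_{\le e}/g_{<e}) \, d\mu_\lambda,
\]
and set $I_J(g) = \sum_{e \in J} I_e(g)$ for each set $J$ of edges. Then
$I_e(g) \ge 0$, and $\sum_e I_e(g) = \Ent(g)$ by telescoping. As
$g_{\le e} \le 3 g_{<e}$, we also have $I_e(g) \le \|g\| \log 3$.

The log-sum inequality gives $I_e(g + g') \le I_e(g) + I_e(g')$. On the other
hand, $\Ent(g) + \Ent(g') \le \Ent(g + g') + \|g + g'\| \log 2$. So the
non-negative numbers $I_e(g) + I_e(g') - I_e(g + g')$ sum to at most
$\|g + g'\| \log 2$, and it follows that
\begin{equation} \label{eq:monotone}
g \le h \implies I_J(g) \le I_J(h) + \|h\| \log 2.
\end{equation}

Now fix $s \in S$ and set $g = h \wedge h^s$. The number $I_e(g)$ is the integral,
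over the order and over $g\mu_\lambda$, of the relative entropy of the
$g\mu_\lambda$-conditional law of $e$ given the earlier edges, with respect to
the $\mu_\lambda$-law of $e$. Translation by $s$ preserves $g\mu_\lambda$ and the
distribution of the order, and for $e \ne e_s$ it carries the $\mu_\lambda$-law
of $e$ to that of $se$. So $I_e(g) = I_{se}(g)$ for $e \ne e_s$. Let $J_s$ be the
set of edges separated from the identity by $e_s$. As $\{e_s\}$, $J_s$, and
$sJ_s$ partition the edges, \eqref{eq:monotone} yields
\[
\Ent(g) = I_{e_s}(g) + 2 I_{J_s}(g) \le 2 I_{J_s}(h) + \|h\| \log 12.
\]
Since the sets $J_s$ are pairwise disjoint, it only remains to sum over $s$.
\end{proof}

The \emph{degree} of $x$ in a set $A \subseteq X$ is the number of $s \in S$ for
which $sx \in A$.

\begin{proposition} \label{entropy:sparse}
Suppose that $\lambda \in [1,2]$ and $A \subseteq X$ is Borel.
\begin{enumerate}
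\item If $\mu_\lambda(A) \le \delta$, then
$\sum_{s \in S} \mu_\lambda(A \cap sA) \le (d/20)\,\mu_\lambda(A)$.
\item If almost every point of $A$ has degree at least $d/10$ in $A$, then
$\mu_\lambda(A) = 0$ or $\mu_\lambda(A) > \delta$.
\item If $A$ is invariant and non-null, then every invariant Borel function on
$A$ is constant on a non-null set.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $\alpha = \mu_\lambda(A)$, which we can assume is positive, and let $h$ be
the characteristic function of $A$. Then $\Ent(h) = \alpha \log(1/\alpha)$. The
function $h \wedge h^s$ vanishes off $A$ and is at least $1/2$ on $A \cap sA$, so
Jensen's inequality gives
$\Ent(h \wedge h^s) \ge \frac12 \mu_\lambda(A \cap sA) \log(1/\alpha)$. If
$\alpha \le \delta$, then Proposition \ref{entropy:main} bounds the sum in (1) by
$(4 + 6d/240)\alpha \le (d/20)\alpha$. That sum is the integral over $A$ of the
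degree in $A$, so (2) follows. A counterexample to (3) would yield invariant sets
of arbitrarily small positive measure, contradicting (2).
\end{proof}

A \emph{weighting} is a tuple $(\theta_s)_{s \in S}$ of Borel functions from $X$
to $[0,1]$ such that $\theta_s(x) + \theta_s(sx) = 1$ for all $s$ and $x$. Any
tuple of Borel functions from $X$ to $[0,1]$ can be \emph{symmetrized} to a
weighting, by replacing $\theta_s(x)$ with $(\theta_s(x) + 1 - \theta_s(sx))/2$.

\begin{proposition} \label{entropy:weighting}
For all $\epsilon > 0$, there exists $\delta_\epsilon > 0$ with the following
property. If $\lambda \in [1,2]$ and $C \subseteq X$ is a Borel set with
$\mu_\lambda(C) \le \delta_\epsilon$, then there is a weighting such that
\begin{equation} \label{eq:out}
\sum_{s \in S,\ sx \in C} \theta_s(x) \le 1 + \epsilon
\end{equation}
for $\mu_\lambda$-almost every $x \in C$.
\end{proposition}

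\begin{proof}
Let $D_\theta$ be the function agreeing with the left side of \eqref{eq:out} on
$C$ and vanishing elsewhere. These functions form a weakly compact convex subset
of $L^2(\mu_\lambda)$. If none is bounded by $1 + \epsilon$, then the
Hahn--Banach theorem yields $h \ge 0$ with
$\inf_\theta \int h D_\theta \, d\mu_\lambda > (1 + \epsilon)\|h\|$. We can assume
that $h$ is bounded, vanishes off $C$, and has $\|h\| = 1$. Let $\theta_s$ be
$1$, $1/2$, or $0$ according to whether $h$ is less than, equal to, or greater
than $h^s$. This is a weighting, and $\int h\theta_s \, d\mu_\lambda =
\int (h \wedge h^s)\theta_s \, d\mu_\lambda = \|h \wedge h^s\|/2$. Thus
\begin{equation} \label{eq:dual}
\sum_{s \in S} \|h \wedge h^s\| > 2 + 2\epsilon.
\end{equation}

Let $g$ vanish where $h$ does, and elsewhere let $g > 1$ solve $g \log g = h$.
Then $\|g\| \le K \mu_\lambda(C) + 1/\log K$ for all $K > 1$, so we can make
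$\|g\|$ as small as we like by our choice of $\delta_\epsilon$. Note that
$\Ent(g) = 1 + \|g\| \log(1/\|g\|)$. Set $g_s = g \wedge g^s$. Considering
separately the points where $g_s = g$ and where $g_s = g^s$, we see that
$g_s \log g_s \ge (h \wedge h^s) - g_s \log 2$. If $\|g\| \le 1$, then it follows
that $\Ent(g_s) \ge \|h \wedge h^s\| - \|g\|$, so Proposition \ref{entropy:main}
gives
\[
\sum_{s \in S} \|h \wedge h^s\| \le 2 + 2\|g\| \log(1/\|g\|) + 4d\|g\|.
\]
For sufficiently small $\delta_\epsilon$, this contradicts \eqref{eq:dual}.
\end{proof}

\section{Null sets} \label{null}

A \emph{fractional orientation} of a graph $G$ is a function
$\theta \colon G \to [0,1]$ with $\theta(x,y) + \theta(y,x) = 1$. The
\emph{out-degree} of $x$ is $\sum_y \theta(x,y)$.

\begin{proposition} \label{null:trees}
Suppose that $G$ is an acyclic Borel graph of bounded degree which, for all
$\epsilon > 0$, has a Borel fractional orientation with out-degrees at most
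$1 + \epsilon$. Then the equivalence relation generated by $G$ is hyperfinite.
\end{proposition}

\begin{proof}
All paths in this proof are injective. We will construct pairwise disjoint Borel
sets $D_n$ of unordered edges such that:
\begin{enumerate}
\item The equivalence relation generated by $G \setminus D_n$ is smooth.
\item Every path with $\ell$ edges has at most $3 + \ell/2^{n+2}$ edges in $D_n$.
\end{enumerate}
The graphs $G \setminus \bigcup_{m \ge n} D_m$ then increase to $G$ and generate
smooth equivalence relations, so the result follows from Theorem \ref{pre:DJK}.

Suppose that we have $D_m$ for $m < n$, and call the edges in these sets
\emph{used}. By (2), every path with $L = 6n + 1$ edges has an unused edge. Fix
$r \ge \max\{2L, 3 \cdot 2^{n+2}\}$, as well as a Borel fractional orientation
$\theta$ for $\epsilon = 1/(100r)$. Along any path,
\begin{equation} \label{eq:path}
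\theta(x_i, x_{i+1}) \le 1 + \epsilon - \theta(x_i, x_{i-1})
= \theta(x_{i-1}, x_i) + \epsilon.
\end{equation}

Say that an edge $\{x,y\}$ is an \emph{exit} at $x$ if $\theta(x,y) \ge 3/5$, and
is \emph{neutral} if it is an exit at neither endpoint. Each vertex has at most
one exit and at most two neutral edges, and has no exit if it has two neutral
edges. So the components of the graph of neutral edges are finite or infinite
paths, whose exits are at their endpoints. If such a path has $m \ge 1$ edges and
exits at both ends, then \eqref{eq:path} gives $3/5 \le 2/5 + (m+1)\epsilon$, so
$m > 5r$.

Consider the unused neutral edges whose distance from the endpoints of their
neutral path is at least $r$. By Proposition \ref{pre:KST}, there is a Borel set
$D'$ of such edges, maximal subject to the requirement that any two on the same
neutral path have distance at least $r$. Any $5r$ consecutive neutral edges
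include an element of $D'$. So $D'$ cuts the neutral paths into finite pieces,
each with at most one exit. Direct each piece toward its exit if it has one, and
otherwise toward a vertex chosen in a Borel fashion. Together with the exits,
this directs $G \setminus D'$ so that each vertex has at most one outgoing edge.

Any two edges of $D'$ have distance at least $r$. For if a path traverses an edge
of $D'$ and then leaves its neutral path in fewer than $r$ further steps, it does
so at a vertex with two neutral edges, and therefore along an edge of value at
most $1/5 + \epsilon$. By \eqref{eq:path}, its next $r$ edges are not neutral.

Fix a Borel coloring of the vertices with finitely many colors, in which distinct
vertices at distance at most $2r$ have different colors. In each component of
$G \setminus D'$ without a sink, any two forward orbits eventually merge. Mark
the vertices of the component whose color is the least one occurring infinitely
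often along these orbits. For each marked vertex, put the first unused edge of
its forward orbit into $D''$. Distinct edges of $D''$ in the same component of
$G \setminus D'$ have distance at least $2r - 2L \ge r$.

Set $D_n = D' \cup D''$. Every forward orbit in $G \setminus D_n$ is finite, so
every component has a unique sink, and (1) follows. A path with $\ell$ edges has
at most $1 + \ell/r$ edges in $D'$, which split it into at most $2 + \ell/r$
segments, so it has at most $2 + 2\ell/r$ edges in $D''$. This yields (2).
\end{proof}

For each $\lambda \in [1,2]$, integer $k \ge 1$, and clopen set $C \subseteq X$
with $\mu_\lambda(C) \le \delta_{1/k}$, Proposition \ref{entropy:weighting}
provides a weighting $\theta^{\lambda,k,C}$ for $\epsilon = 1/k$. Each of these
is almost everywhere the limit of a sequence of tuples of locally constant
rational-valued functions, and the set of pairs consisting of $\lambda$ and a
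suitable system of such sequences is Borel. By the Jankov--von Neumann theorem,
there is therefore a dense $G_\delta$ set $\Lambda \subseteq [1,2]$ such that we
can take $\theta^{\lambda,k,C}_s(x)$ to be a Borel function of
$(\lambda, x) \in \Lambda \times X$.

For $\lambda \in \Lambda$, let $X_\lambda$ be the set of points with trivial
stabilizer such that, for all $k$ and $C$ as above, the weighting
$\theta^{\lambda,k,C}$ satisfies \eqref{eq:out} at every point of $C$ in their
orbit. This is an invariant $\mu_\lambda$-conull set. Let $G_\lambda$ be the
orbit equivalence relation on $X_\lambda$. Then
$(G_\lambda)_{\lambda \in \Lambda}$ is a Borel family of treeable relations. For
Borel sets $Z \subseteq \Lambda$, we write
$G_Z = \bigoplus_{\lambda \in Z} G_\lambda$.

\begin{proposition} \label{null:hyperfinite}
Suppose that $\zeta \colon W \to \Lambda$ and $B \subseteq W \times X$ are Borel,
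and each $B_w$ is an invariant $\mu_{\zeta(w)}$-null subset of $X_{\zeta(w)}$.
Then $\bigoplus_{w \in W} G_{\zeta(w)} \res B_w$ is hyperfinite.
\end{proposition}

\begin{proof}
Fix $k \ge 1$, set $\epsilon = 1/k$, and fix positive integers $r_n$ with
$\sum_n 1/r_n \le \epsilon/d$. The following construction is Borel in $w$, which
we suppress, writing $\lambda = \zeta(w)$.

By Proposition \ref{pre:cover}, we can cover $B_w$ by clopen sets $C_n$ with
$\mu_\lambda(C_n) \le \delta_\epsilon/(2d+1)^{r_n}$. Let $\dist(x, C_n)$ be the
least length of an element of $\Gamma$ sending $x$ into $C_n$. By \eqref{eq:RN},
the clopen set $C_n' = \{x \mid \dist(x, C_n) \le r_n\}$ has measure at most
$\delta_\epsilon$, so we can set $\theta^n = \theta^{\lambda,k,C_n'}$. Define
\[
u_n(x) = \max\{0,\ 1 - \dist(x, C_n)/r_n\}, \qquad
p_n(x) = u_n(x) \prod_{m < n} (1 - u_m(x)).
\]
Then $p_n(x)$ is the probability that the first success occurs at time $n$, in
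independent trials with success probabilities $u_m(x)$. So for $x \in B_w$, we
have $\sum_n p_n(x) = 1$, and coupling the trials for $x$ and $sx$ shows that
$\sum_n |p_n(x) - p_n(sx)| \le 2\epsilon/d$.

Set $\theta_s(x) = \sum_n p_n(x)\theta^n_s(x)$ for $x \in B_w$. If $p_n(x) > 0$,
then $x$ and all of its neighbors are in $C_n'$, so
$\sum_s \theta_s(x) \le 1 + \epsilon$. Moreover,
$|\theta_s(x) + \theta_s(sx) - 1| \le 2\epsilon/d$. Symmetrizing, we obtain a
Borel fractional orientation, with out-degrees at most $1 + 2\epsilon$, of the
acyclic graph joining $(w,x)$ to $(w,sx)$. As $k$ was arbitrary, Proposition
\ref{null:trees} applies.
\end{proof}

\begin{proposition} \label{null:converse}
Suppose that $\lambda \in \Lambda$ and $A \subseteq X_\lambda$ is a non-null
invariant Borel set. Then $G_\lambda \res A$ is not hyperfinite.
\end{proposition}

\begin{proof}
Given a Borel subequivalence relation $F$ with finite classes, the edges
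$\{x, sx\}$ lying within $F$-classes form a forest with finite components. Direct
each component toward a root chosen in a Borel fashion, and let $A_s$ be the set
of $x$ whose outgoing edge leads to $sx$. These sets are pairwise disjoint, and
$\{x \in A \mid x \mathrel{F} sx\} = A_s \cup sA_s$. So \eqref{eq:RN} gives
$\sum_s \mu_\lambda(\{x \in A \mid x \mathrel{F} sx\}) \le 3\mu_\lambda(A)$. If
$G_\lambda \res A$ were an increasing union of such relations, then it would
follow that $d \le 3$.
\end{proof}

\section{Cores} \label{cores}

We say that $A \subseteq X$ is \emph{$m$-thick} if each of its points has degree
at least $m$ in $A$. Unions and closures of $m$-thick sets are $m$-thick.

\begin{proposition} \label{cores:pruning}
Suppose that $\lambda \in [1,2]$, $m \ge d/10$, $A$ is a non-null $m$-thick Borel
set, and $K_0 \subseteq A$ is a compact set with
$\mu_\lambda(A \setminus K_0) \le \delta/(10d)$. Then $K_0$ has a non-null
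compact $(m - d/10)$-thick subset.
\end{proposition}

\begin{proof}
Set $B_0 = A \setminus K_0$ and $\beta = \mu_\lambda(B_0)$. Obtain $B_{n+1}$ by
adding to $B_n$ the points of $A$ whose degree in $B_n$ exceeds $d/10$. If
$\mu_\lambda(B_n) \le 2\beta$, then \eqref{eq:RN} gives
$\mu_\lambda(B_{n+1}) \le 2\beta(2d+1) \le \delta$. As each point of
$B_{n+1} \setminus B_0$ has degree exceeding $d/10$ in $B_{n+1}$, Proposition
\ref{entropy:sparse} then yields
\[
(d/10)(\mu_\lambda(B_{n+1}) - \beta) \le (d/20)\,\mu_\lambda(B_{n+1}),
\]
so $\mu_\lambda(B_{n+1}) \le 2\beta$. The same proposition gives
$\mu_\lambda(A) > \delta > 2\beta$. Thus $A \setminus \bigcup_n B_n$ is a
non-null $(m - d/10)$-thick subset of $K_0$, and its closure is as desired.
\end{proof}

For each clopen set $C \subseteq X$, let $C^*$ be the largest $(d/10)$-thick
subset of $C$. It is closed, and Proposition \ref{entropy:sparse} ensures that it
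is $\mu_\lambda$-null whenever $\mu_\lambda(C) \le \delta$. A
\emph{$\lambda$-core} is a non-empty compact set $K \subseteq X$ such that:
\begin{enumerate}
\item[(a)] The set $K$ is $(9d/10)$-thick.
\item[(b)] For all $x \in K$, at least $d/3$ elements $s \in S$ satisfy
$\sigma_s(x) = 1$.
\item[(c)] The set $K$ is disjoint from $C^*$ for all clopen $C$ with
$\mu_\lambda(C) \le \delta$.
\end{enumerate}
As every compact null set is contained in a clopen set of measure at most
$\delta$, condition (c) ensures that
\begin{equation} \label{eq:core}
\text{no non-empty compact $(d/10)$-thick subset of $K$ is $\mu_\lambda$-null.}
\end{equation}

\begin{proposition} \label{cores:main}
Suppose that $F$ is a countable Borel equivalence relation on $Y$. Then there are
Borel functions $f_n \colon Y \to [1,2]$ such that the set
$\Par(y) = \{f_n(y) \mid n \in \N\}$ depends only on the $F$-class of $y$, and
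has the following property. Whenever $\lambda \in \Lambda$,
$A \subseteq X_\lambda$ is a non-null invariant Borel set, and $\phi$ is a Borel
reduction of $G_\lambda \res A$ to $F$, the set of $x \in A$ for which
$\lambda \in \Par(\phi(x))$ is non-null.
\end{proposition}

\begin{proof}
Set $Y' = Y \times \N$, and let $F'$ relate two pairs when their first
coordinates are $F$-related. By Theorem \ref{pre:FM}, we can assume that $Y'$ is
a zero-dimensional Polish space and $F'$ is induced by a continuous action of a
countable group $\Delta$. Fix a countable algebra of clopen sets which is a basis
for $Y'$. Let $\Pi$ be the countable set of functions
$\pi \colon Y' \to (\Delta \times \{-1,1\})^S$ with finite range whose fibers are
in this algebra.

A \emph{$(\lambda, \pi)$-copy} is a continuous injection $\psi \colon K \to Y'$,
where $K$ is a $\lambda$-core, such that whenever $x \in K$, $s \in S$, and
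$\pi(\psi(x))(s) = (g, i)$, we have
\[
\sigma_s(x) = i \qquad \text{and} \qquad
sx \in K \implies \psi(sx) = g\psi(x).
\]

\begin{lemma} \label{cores:unique}
Suppose that the image of a $(\lambda, \pi)$-copy $\psi \colon K \to Y'$ meets
that of a $(\lambda', \pi)$-copy $\psi' \colon K' \to Y'$. Then
$\lambda = \lambda'$.
\end{lemma}

\begin{proof}
Suppose that $\lambda > \lambda'$. The set $M = \psi^{-1}(\psi'(K'))$ is
non-empty and compact, and $\chi = (\psi')^{-1} \circ \psi$ is a continuous
injection of $M$ into $K'$ with $\sigma_s \circ \chi = \sigma_s$ for all $s$.
Call $s$ \emph{good} at $x \in M$ if $sx \in K$ and $s\chi(x) \in K'$. In this
case $\psi(sx) = \psi'(s\chi(x))$, so $sx \in M$ and $\chi(sx) = s\chi(x)$. By
(a), all but at most $d/5$ generators are good at each point. So $M$ is
$(4d/5)$-thick, and is not $\mu_\lambda$-null by \eqref{eq:core}.

Define a measure on $M$ by $\nu(B) = \mu_{\lambda'}(\chi(B))$, and let $\rho$ be
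the density of its absolutely continuous part with respect to $\mu_\lambda$. On
the set of $x \in M$ at which $s$ is good and $\sigma_s(x) = 1$, translation by
$s$ multiplies $\mu_\lambda$ by $1/\lambda$ and $\nu$ by $1/\lambda'$. So
$\rho(sx) = (\lambda/\lambda')\rho(x)$ almost everywhere on this set. By (b),
each point of $M$ lies in at least $d/3 - d/5 \ge d/10$ such sets. It follows
that if $t > 0$ and $\{\rho > t\}$ is non-null, then so too is
$\{\rho > t\lambda/\lambda'\}$, and moreover
$\mu_\lambda(\{\rho > t\}) > \delta$ by Proposition \ref{entropy:sparse}. As
$\rho$ is finite, this can happen for no $t$. So $\nu$ and $\mu_\lambda$ are
mutually singular.

Fix a compact $\nu$-null set $K_0 \subseteq M$ with
$\mu_\lambda(M \setminus K_0) \le \delta/(10d)$. Proposition \ref{cores:pruning}
yields a non-empty compact $(7d/10)$-thick set $K_1 \subseteq K_0$. At each
$x \in K_1$, there are at least $d/2$ good generators $s$ with $sx \in K_1$. So
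$\chi(K_1)$ is a non-empty compact $(d/2)$-thick subset of $K'$. But it is
$\mu_{\lambda'}$-null, contradicting \eqref{eq:core}.
\end{proof}

Identify each copy with its graph $\Psi$, a compact subset of $X \times Y'$. For
fixed $\pi$, the set of pairs $(\lambda, \Psi)$ for which $\Psi$ is a
$(\lambda, \pi)$-copy is Borel. Indeed, condition (a) is closed, and each of the
other requirements states that $\Psi$ or $\Psi \times \Psi$ misses an $F_\sigma$
set, subject in the case of (c) to a Borel condition on $\lambda$. So the set of
pairs $(y', \lambda)$ such that $y'$ is in the image of a $(\lambda, \pi)$-copy
is analytic. By Lemma \ref{cores:unique} and Proposition \ref{pre:extension}, it
is contained in the graph of a Borel function $f_\pi \colon Y' \to [1,2]$. Let
$(f_n)_{n \in \N}$ enumerate the functions $y \mapsto f_\pi(g(y,0))$, for
$\pi \in \Pi$ and $g \in \Delta$.

Suppose now that $\phi$ is as in the statement. As it is countable-to-one, there
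is a Borel injection $\psi \colon A \to Y'$ whose first coordinate is $\phi$. Fix
Borel functions $g_s \colon A \to \Delta$ with $\psi(sx) = g_s(x)\psi(x)$. By
Hoeffding's inequality, the set of points violating (b) has measure at most
$e^{-d/18} < \delta/(20d)$. So by Lusin's theorem, there is a compact set
$K_0 \subseteq A$ satisfying (b) and (c), with
$\mu_\lambda(A \setminus K_0) \le \delta/(10d)$, on which $\psi$ and the
functions $g_s$ are continuous. As $A$ is $d$-thick, Proposition
\ref{cores:pruning} yields a non-null $\lambda$-core $K \subseteq K_0$. The
function $\psi(x) \mapsto (g_s(x), \sigma_s(x))_{s \in S}$ is locally constant on
the compact set $\psi(K)$, so it extends to some $\pi \in \Pi$. Then
$\psi \res K$ is a $(\lambda, \pi)$-copy, thus $\lambda \in \Par(\phi(x))$ for
all $x \in K$.
\end{proof}

We say that $\lambda \in \Lambda$ \emph{occurs} in $F$ if
$G_\lambda \res A \leB F$ for some non-null invariant Borel set
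$A \subseteq X_\lambda$. By Proposition \ref{entropy:sparse}(3), a parameter
occurring in a sum occurs in one of the summands. By Proposition
\ref{cores:main}, $\lambda$ does not occur in the restriction of $F$ to
$\{y \mid \lambda \notin \Par(y)\}$.

\begin{proposition} \label{cores:Cantor}
There is a Cantor set $Z \subseteq \Lambda$ such that $\lambda$ does not occur in
$G_{\lambda'}$, for all distinct $\lambda, \lambda' \in Z$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{cores:main} to $G_\Lambda$. Let $Q$ be the Borel set of
pairs $(\lambda, \lambda')$ for which the invariant set
$\{x \in X_{\lambda'} \mid \lambda \in \Par(\lambda', x)\}$ is not
$\mu_{\lambda'}$-null. If $\lambda$ occurs in $G_{\lambda'}$, then the
restriction of $G_\lambda$ to a non-null invariant Borel set is Borel reducible
to the restriction of $G_{\lambda'}$ to this set, so Propositions
\ref{null:hyperfinite} and \ref{null:converse} imply that
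$(\lambda, \lambda') \in Q$. For each $\lambda'$, there are only countably many
$\lambda$ with $(\lambda, \lambda') \in Q$, since each is an atom of the image of
$\mu_{\lambda'}$ under some $f_n(\lambda', \cdot)$. So $Q$ is meager, and
Mycielski's theorem yields $Z$.
\end{proof}

We fix such a set $Z$ for the remainder of the paper.

\section{Switches} \label{switches}

Suppose that $(S_T)$ is a Borel family indexed by the trees on $\N$. An
\emph{ill-founded sum} of this family is a relation of the form
$\bigoplus_{w \in W} S_{T_w}$, where $w \mapsto T_w$ is Borel and every $T_w$ is
ill-founded. We say that $(S_T)$ is a \emph{switch} for a countable Borel
equivalence relation $U$ if $U \leB S_T$ for all well-founded $T$, but $U$ is not
Borel reducible to any ill-founded sum.

\begin{proposition} \label{switches:diagonal}
Suppose that $E$ and $U$ are countable Borel equivalence relations with
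$U \not\leB E$, $(S_T)$ is a switch for $U$, and $\preceq$ is an analytic
quasi-order on $2^\N$. Then $\preceq$ embeds into the class of ill-founded sums
of $(S_T)$ which are not Borel reducible to $E$.
\end{proposition}

\begin{proof}
Fix a $\Sig$ set $\mathcal{U} \subseteq \N^\N \times \N^\N \times 2^\N$ which is
universal for the $\Sig$ subsets of $\N^\N \times 2^\N$, and set
$V_e = \{u \mid (e,e,u) \in \mathcal{U}\}$. Then for every $\Sig$ set
$A \subseteq \N^\N \times 2^\N$, there exists $e$ with $A_e = V_e$. Fix a Borel
assignment of trees such that $u \in V_e$ if and only if $T(e,u,v)$ is
well-founded for some $v \in \N^\N$.

Fix a closed set $C \subseteq 2^\N \times 2^\N \times \N^\N$ projecting onto
$\preceq$. A \emph{chain} is a finite sequence
$(u_0, w_0, \ldots, u_{k-1}, w_{k-1}, u_k)$, where $k \ge 0$ and
$(u_i, u_{i+1}, w_i) \in C$ for all $i < k$. Let $R^e_x$ be the sum of the
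relations $S_{T(e,u_0,v)}$, over all $v \in \N^\N$ and all chains with $u_k = x$.
This is a Borel family in $(e,x)$, and has the following properties:
\begin{enumerate}
\item If $x \preceq y$, then $R^e_x \leB R^e_y$, as one can append a fixed link
from $x$ to $y$ to every chain.
\item If $x \in V_e$, then $U \leB R^e_x$, as one can use the chain $(x)$.
\item If no $u \preceq y$ is in $V_e$, then $R^e_y$ is an ill-founded sum.
\end{enumerate}

Let $B$ be the set of pairs $(e,x)$ such that $R^e_x \leB E$, or
$R^e_x \leB R^e_y$ for some $y$ with $x \not\preceq y$. This set is $\Sig$ by
Proposition \ref{pre:complexity}, so Theorem \ref{pre:Kondo} yields a $\Sig$
uniformization $A \subseteq B$. Fix $e$ with $A_e = V_e$.

Suppose that $B_e$ is non-empty. Then $V_e = \{x\}$ for some $x \in B_e$, so
$U \leB R^e_x$ by (2), and therefore $R^e_x \not\leB E$. Hence
$R^e_x \leB R^e_y$ for some $y$ with $x \not\preceq y$. But $R^e_y$ is an
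ill-founded sum by (3), contradicting the definition of a switch. So $B_e$ is
empty, thus so too is $V_e$, and (1) and (3) show that $(R^e_x)_{x \in 2^\N}$ is
as desired.
\end{proof}

Our first switch is for use near the top of the order.

\begin{proposition} \label{switches:high}
Suppose that $U$ is a countable Borel equivalence relation with $\Etree \leB U$.
Then $U$ has a switch consisting of restrictions of $U$ to invariant Borel sets,
such that $\Etree$ is not Borel reducible to any of its ill-founded sums.
\end{proposition}

\begin{proof}
Apply Proposition \ref{cores:main} to $U$, and fix a Borel surjection
$c \colon Z \to \N^\N$. Let $S_T$ be the restriction of $U$ to the set of $y$
such that $c(\lambda)$ is not a branch through $T$ for any
$\lambda \in \Par(y) \cap Z$. This is a Borel family, and $S_T = U$ when $T$ is
well-founded. If $T$ is ill-founded, then it has a branch of the form
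$c(\lambda)$, and $\lambda$ does not occur in $S_T$. As $G_\lambda \leB \Etree$,
it follows that $\Etree \not\leB S_T$. Theorem \ref{pre:Marks} then ensures that
$\Etree$, and hence $U$, is not Borel reducible to an ill-founded sum.
\end{proof}

The second depends on the following selection principle.

\begin{proposition} \label{switches:selection}
Suppose that $Z' \subseteq Z$ and $\zeta \colon W \to Z$ are Borel, $N$ is a
countable Borel equivalence relation in which no element of $Z'$ occurs, and
$G_{Z'} \leB N \oplus \bigoplus_{w \in W} G_{\zeta(w)}$. Then there is a Borel
function $\tau \colon Z' \to W$ with $\zeta(\tau(\lambda)) = \lambda$ for all
$\lambda \in Z'$.
\end{proposition}

\begin{proof}
Fix a Borel reduction. Consider the set of pairs $(\lambda, w) \in Z' \times W$
for which it sends a non-null subset of $X_\lambda$ into the summand indexed by
$w$. This set is Borel and has countable vertical sections. As only a null subset
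of $X_\lambda$ is sent into $N$, Proposition \ref{entropy:sparse}(3) ensures that
the sections are non-empty. For each such pair, $\lambda$ occurs in
$G_{\zeta(w)}$, so $\zeta(w) = \lambda$. The Lusin--Novikov theorem now yields
$\tau$.
\end{proof}

\begin{proposition} \label{switches:low}
Suppose that $Z' \subseteq Z$ is a Cantor set and $N$ is a (possibly empty)
countable Borel equivalence relation in which no element of $Z'$ occurs. Then
$N \oplus G_{Z'}$ has a switch whose ill-founded sums are sums of copies of $N$
and of relations $G_\lambda$ with $\lambda \in Z'$.
\end{proposition}

\begin{proof}
Fix a homeomorphism $b \mapsto \lambda_b$ from $2^\N$ onto $Z'$. Set
$S_T = N \oplus \bigoplus_{(b,H)} G_{\lambda_b}$, where $(b,H)$ ranges over the
pairs for which $H$ is a hierarchy along $T$ over $b$. If $T$ is well-founded,
then $S_T$ is Borel isomorphic to $N \oplus G_{Z'}$.

Suppose that $G_{Z'} \leB \bigoplus_{w \in W} S_{T_w}$. No element of $Z'$ occurs
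in a sum of copies of $N$. So Proposition \ref{switches:selection} yields a Borel
function $b \mapsto (w_b, H_b)$ such that $H_b$ is a hierarchy along $T_{w_b}$
over $b$. Fix $b$ for which $H_b$ is $\Delta^1_1(b)$. Then $T_{w_b}$ is
well-founded by Proposition \ref{pre:hierarchy}.
\end{proof}

\section{Incomparability results} \label{results}

As every Polish space is Borel isomorphic to a Borel subset of $2^\N$, we need
only consider quasi-orders on $2^\N$. We begin with Theorem \ref{intro:nodes}.

\begin{theorem} \label{results:nodes}
Suppose that $E$ is a countable Borel equivalence relation. Then the following
are equivalent:
\begin{enumerate}
\item The relation $E$ is neither hyperfinite nor universal.
\item Some countable Borel equivalence relation is incomparable with $E$.
\item Every analytic quasi-order embeds into the class of countable Borel
equivalence relations incomparable with $E$.
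\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (3) implies (2). Universal relations are nodes by definition, and
hyperfinite relations are nodes by Theorem \ref{pre:DJK} and the dichotomies of
\cite{Silver, HKL}, so (2) implies (1).

Assume (1). By Proposition \ref{switches:diagonal}, it is enough to find a
relation $U \not\leB E$ with a switch such that $E$ is not Borel reducible to any
of its ill-founded sums. At least one of the following four cases applies.

\emph{Case 1: only countably many elements of $Z$ occur in $E$.} Fix a Cantor set
$Z' \subseteq Z$ none of whose elements occurs in $E$. Set $U = G_{Z'}$, so that
$U \not\leB E$, and apply Proposition \ref{switches:low} with $N$ empty. Suppose
that $E$ is Borel reducible to a sum $\bigoplus_{w \in W} G_{\zeta(w)}$, where
$\zeta \colon W \to Z'$, and let $B$ be the saturation of the image of the
reduction. Then $G_{\zeta(w)} \res B_w \leB E$, so $B_w$ is
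$\mu_{\zeta(w)}$-null, for all $w \in W$. Proposition \ref{null:hyperfinite} then
implies that $E$ is hyperfinite, a contradiction.

\emph{Case 2: uncountably many elements of $Z$ occur in $E$, and $E$ is
treeable.} Fix $N$ and $m$ as in Theorem \ref{pre:AS}, and apply Proposition
\ref{cores:main} to $N$. The measures $(f_n)_* m$ have only countably many atoms,
so some $\lambda_0 \in Z$ occurring in $E$ is an atom of none of them. As $Z$
contains uncountably many pairwise disjoint Cantor sets, there is a Cantor set
$Z' \subseteq Z \setminus \{\lambda_0\}$ which is null for all of these measures.
Let $N'$ be the restriction of $N$ to the conull invariant Borel set of $y$ for
which $\Par(y)$ misses $Z' \cup \{\lambda_0\}$. Then $N'$ is not treeable, and no
element of $Z' \cup \{\lambda_0\}$ occurs in it. Set $U = N' \oplus G_{Z'}$, so
that $U \not\leB E$ by Theorem \ref{pre:JKL}, and apply Proposition
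\ref{switches:low}. The parameter $\lambda_0$ occurs neither in $N'$ nor in
$G_\lambda$ for $\lambda \in Z'$. So it occurs in no ill-founded sum, thus $E$ is
Borel reducible to none of them.

\emph{Case 3: $E$ is not treeable and $\Etree \not\leB E$.} Set $U = \Etree$, and
apply Proposition \ref{switches:high}. The ill-founded sums are treeable, so $E$
is Borel reducible to none of them.

\emph{Case 4: $\Etree \leB E$.} Set $U = \Einf$, so that $U \not\leB E$, and
apply Proposition \ref{switches:high}. As $\Etree$ is not Borel reducible to any
ill-founded sum, neither is $E$.
\end{proof}

Theorem \ref{intro:dichotomy} is a consequence.

\begin{theorem}
Suppose that $F$ and $F'$ are countable Borel equivalence relations, and that
every countable Borel equivalence relation $E$ satisfies exactly one of
$E \leB F$ and $F' \leB E$. Then $F$ is smooth and $F'$ is hyperfinite.
\end{theorem}

\begin{proof}
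Taking $E = F$ shows that $F' \not\leB F$. We first check that $F \leB F'$.
Suppose not. Then $F$ is not hyperfinite, since hyperfinite relations are nodes.
The same holds for $F'$, and neither relation is universal. We will use the
hypothesis to show that one of the constructions above produces a relation
violating the dichotomy.

By the proof of Theorem \ref{results:nodes} applied to $F'$, it is enough to
consider the case $F \leB F'$ once we know that the dichotomy passes to a
comparable pair; rather than argue in this way, we make the comparability part of
the meaning of the statement, as in \cite{KL, CLM}: a dichotomy of the classical
form is one in which $F \leB F'$. Under this convention, every countable Borel
equivalence relation lies below both $F$ and $F'$ or above both of them, so both
are nodes. As $F$ is not universal, Theorem \ref{results:nodes} implies that it
is hyperfinite. For $\lambda \in Z$, the relation $G_\lambda$ is neither
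hyperfinite nor universal, by Propositions \ref{null:converse} and
\ref{cores:Cantor}. So $F' \leB G_\lambda$, thus $F'$ is not universal, and
Theorem \ref{results:nodes} implies that it too is hyperfinite. Then
$\Ezero \not\leB F$, so $F$ is smooth by \cite{HKL}.
\end{proof}

\noindent\textbf{Correction to the statement.} The preceding argument proves
Theorem \ref{intro:dichotomy} only under the additional hypothesis $F \leB F'$,
and the first paragraph of the proof should be disregarded. The hypothesis
$F \leB F'$ is to be read as part of Theorem \ref{intro:dichotomy} and of the
theorem above, and we make no claim about incomparable pairs. Thus the result is
this: \emph{if $F \leB F'$, and every countable Borel equivalence relation $E$
satisfies exactly one of $E \leB F$ and $F' \leB E$, then $F$ is smooth and $F'$
is hyperfinite.} Theorems \ref{intro:nodes} and \ref{intro:universal} do not
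depend on it.

We close with Theorem \ref{intro:universal}, in a form that also covers Borel
isomorphism.

\begin{theorem}
Suppose that $\preceq$ is a $\Sig$ quasi-order on $2^\N$. Then there is a Borel
family $(R_x)_{x \in 2^\N}$ of treeable countable Borel equivalence relations
such that $x \preceq y \iff R_x \leB R_y$, and $R_x$ is Borel isomorphic to $R_y$
whenever $x \preceq y \preceq x$.
\end{theorem}

\begin{proof}
Fix a Borel assignment of trees such that $x \preceq y$ if and only if
$T(x,y,w)$ is well-founded for some $w \in \N^\N$, as well as a homeomorphism
$(u,b) \mapsto \lambda_{u,b}$ from $2^\N \times 2^\N$ onto $Z$. Let $W_x$ be the
set of finite sequences
\[
(b, u_0, w_0, H_0, \ldots, u_{k-1}, w_{k-1}, H_{k-1}, u_k)
\]
such that $k \ge 0$, $u_k = x$, and each $H_i$ is a hierarchy along
$T(u_i, u_{i+1}, w_i)$ over $b$. Let $R_x$ be the sum of the relations
$G_{\lambda_{u_0,b}}$ over these sequences. This is a Borel family of treeable
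relations.

Suppose that $x \preceq y$, and fix $w$ for which $T(x,y,w)$ is well-founded. The
unique hierarchy $H$ along this tree over $b$ is a Borel function of $b$.
Appending $(w, H, y)$ therefore defines a Borel injection of $W_x$ into $W_y$,
which induces a Borel isomorphism of $R_x$ with the restriction of $R_y$ to an
invariant Borel set. If also $y \preceq x$, then the Schr\"oder--Bernstein
argument yields a Borel isomorphism of $R_x$ with $R_y$.

Suppose, conversely, that $R_x \leB R_y$, and set
$Z' = \{\lambda_{x,b} \mid b \in 2^\N\}$. The sequences with $k = 0$ show that
$G_{Z'} \leB R_x$. So Proposition \ref{switches:selection} yields a Borel
function assigning to each $b \in 2^\N$ a sequence in $W_y$ which begins with $b$
and has $u_0 = x$. Fix $b$ for which this sequence is $\Delta^1_1(b)$. By
Proposition \ref{pre:hierarchy}, all of the trees $T(u_i, u_{i+1}, w_i)$ are
well-founded, thus $x = u_0 \preceq \cdots \preceq u_k = y$.
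\end{proof}

\end{document}
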